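\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rem}[defi]{Remark}
\newtheorem{ex}[defi]{Example}
\theoremstyle{plain}
\newtheorem{lemma}[defi]{Lemma}
\newtheorem{theo}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{cor}[defi]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\uno}{\mathbf{1}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ad}{\operatorname{ad}}

\title[Entire logarithmic signatures via shuffle algebra]{Entire logarithmic signatures of rough paths\\ via shuffle algebra}
\author{Claude}
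\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the rough paths whose logarithmic signature has infinite radius of convergence. For a weakly geometric $p$-rough path, with any $p\geq1$, this happens exactly when the logarithmic signature is conjugate, by the signature of an initial piece of the path, to a Lie polynomial of degree at most $p$. The path may take values in a Banach space. The case $p=1$ is the conjecture of Lyons and Sidorova in its conjugation-invariant form. We also characterize the same paths by the existence of continuous logarithms for their unitary developments. The proof starts from the linear equation that describes conditionally monotone cumulants in shuffle algebra, and evaluates its analogue on matrices for which it is no longer invertible.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

The \emph{signature} of a path $x$ in a vector space $V$ is the series $S$ of its iterated integrals. It is a character on the shuffle algebra, and it determines the path up to tree-like pieces \cite{HL,BGLY}. By a theorem of K.-T.~Chen \cite{Chen}, the \emph{logarithmic signature} $\rho=\log S$ is a Lie series. Substituting matrices $A_j$ for the letters turns $S$ into the solution at the final time of
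\[
 dY_t=Y_t\sum_jA_j\,dx^j_t,\qquad Y_0=1,
\]
and turns $\rho$ into the \emph{Magnus expansion} of that solution \cite{Mag}. The components of $S$ decay factorially. Those of $\rho$ usually do not, and this limits the use of the Magnus expansion in control theory and numerical integration.

T.~Lyons and N.~Sidorova \cite{LS} proved that $\rho$ has finite radius of convergence for two classes of paths, one of monotone and one of piecewise linear paths. They conjectured that straight lines are the only exception among paths of bounded variation. Conjugation by a signature preserves an infinite radius, so the conjecture has to be read up to conjugation (cf.~\cite{BGW}). P.~Friz, T.~Lyons and A.~Seigal \cite{FLS} settled the case in which $\rho$ is a polynomial. H.~Boedihardjo, X.~Geng and S.~Wang \cite{BGW} showed that an infinite radius forces a system of identities for iterated integrals of exponential one-forms. They deduced that a path of bounded variation is a line if the radius is infinite on \emph{every} subinterval. We also recall a recent preprint, which we believe to be by E.~Boguslavskaya, treating paths of bounded variation in finite dimension through isospectrality, resonant matrix developments and the tree structure of the group of signatures. We have not been able to verify this reference, and we claim no priority for that case.

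The question makes sense for every rough path in the sense of Lyons \cite{Lyo}, and lines are then no longer the only examples. If $Q$ is a Lie polynomial of degree at most $p$, the \emph{pure rough path} $t\mapsto\exp(tQ)$ has finite $p$-variation \cite{BGS}, and its logarithmic signature is $Q$. The simplest instance stays at one point while accumulating area. The problem we solve is whether there are any further examples.

Our starting point comes from non-commutative probability. A.~Celestino and K.~Ebrahimi-Fard \cite{CEF} describe conditionally monotone convolution as a product of pairs $(\beta,\Psi)$, where $\Psi$ is a character and $\beta$ is a linear form transported by an action $\theta$ of the characters:
\[
 (\beta_1,\Psi_1)(\beta_2,\Psi_2)=\big(\beta_2+\theta_{\Psi_2}(\beta_1),\,\Psi_1*\Psi_2\big).
\]
Once the logarithm $\rho'$ of $\Psi$ is regarded as known, the conditionally monotone cumulants $\mathsf P$ are given by the \emph{linear} equation
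\begin{equation}
\label{eq:CEF}
 \beta=W_{\rho'}(\mathsf P),\qquad W_{\rho'}=\frac{\ee^{r_{\lhd\rho'}}-\id}{r_{\lhd\rho'}},
\end{equation}
where $r_{\lhd\rho'}$ is the infinitesimal action \cite[Defs.~4.1 and 5.2]{CEF}. In their graded setting, $W_{\rho'}$ is always invertible. For a matrix action it has a cokernel at each eigenvalue in $2\pi\ii\Z\setminus\{0\}$, so the mere existence of $\mathsf P$ constrains $\beta$. For signatures, $\beta$ is a line integral along the path. We show that these linear constraints, taken over all unitary developments, determine the shape of the path.

\subsection*{Contributions of the paper}

Our main result is Theorem~\ref{thm:main}. For any $p\geq1$, the logarithmic signature of a weakly geometric $p$-rough path has infinite radius of convergence if and only if
\[
 S=U\exp(Q)\,U^{-1},
\]
where $U$ is the signature of an initial piece of the path and $Q$ is a Lie polynomial of degree at most $p$. Corollary~\ref{cor:reduced} describes the reduced paths with this property. Theorem~\ref{thm:floquet} reaches the same conclusion with no convergence assumption: it suffices that the unitary developments admit continuous logarithms. To our knowledge, the classification is new for every $p>1$ and for infinite-dimensional $V$, and Theorem~\ref{thm:floquet} is new even for smooth paths in the plane.

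Several ingredients have precedents. The poles of $z/(\ee^z-1)$ are a classical obstruction to the convergence of the Magnus expansion \cite{Mag,MN}, and they also drive the arguments in \cite{LS,BGW}. Unitary developments were used to separate signatures by Chevyrev and Lyons \cite{CL}. Locating a path by integrating localized one-forms is an idea from \cite{LQ,BGLY}. The step we add is to read the constraints as the invariance, under a circle action, of a non-zero distribution carried by the developed path. The path must then contain a whole orbit.

\subsection*{Organization of the paper}

Section~\ref{sec:prelim} fixes the notation for characters, rough paths and developments. In Section~\ref{sec:cond} we obtain the analogue of \eqref{eq:CEF} and the constraints it imposes. Section~\ref{sec:dist} converts them into an invariant distribution, and Section~\ref{sec:main} contains the classification. Section~\ref{sec:floquet} deals with continuous logarithms.

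\section{Signatures and their logarithms}
\label{sec:prelim}

\subsection{Characters on the shuffle algebra}

Let $V$ be a real Banach space. We complete its tensor powers $V^{\otimes n}$ with respect to norms that are invariant under permutations of the factors and satisfy $\|a\otimes b\|\leq\|a\|\|b\|$, both for tensors and for bounded functionals. We assume that the words $e_1\cdots e_n:=e_1\otimes\cdots\otimes e_n$, with $e_j\in V^*$, separate the points of $V^{\otimes n}$. These conditions hold for the usual norms in finite dimension, for Hilbert tensor norms, and for the injective norms over any Banach space.

An element $u=(u^{(n)})_{n\geq0}$ of the algebra $T((V))=\prod_{n\geq0}V^{\otimes n}$ defines a linear form $\langle u,\cdot\rangle$ on words. Let $G$ be the group of elements that are \emph{characters} for the shuffle product, and let $\mathfrak g$ be the Lie algebra of \emph{infinitesimal characters}, or Lie series. The map $\exp:\mathfrak g\to G$ is a bijection \cite[Ch.~3]{Reu}. A \emph{Lie polynomial} is an element of $\mathfrak g$ with finitely many non-zero components. For $u\in G$, the component $(u^{-1})^{(n)}$ is $(-1)^n$ times the reversal of $u^{(n)}$.

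\begin{defi}
The \emph{radius of convergence} of $u\in T((V))$ is that of the power series $\sum_n\|u^{(n)}\|z^n$. We call $u$ \emph{entire} if this radius is infinite.
\end{defi}

Entire elements form a subalgebra. Since inversion in $G$ preserves the norms of the components, the entire characters form a group, denoted by $\G$.

\subsection{Rough paths}

We identify a rough path with the path of its partial signatures. A \emph{control} is a continuous, non-negative, superadditive function $\omega(s,t)$, $0\leq s\leq t\leq1$, that vanishes on the diagonal.

\begin{defi}
Let $p\geq1$. A \emph{$p$-rough path} is a map $X:[0,1]\to G$ with $X_0=\uno$ whose increments $X_{s,t}:=X_s^{-1}X_t$ satisfy
\[
 \|X^{(n)}_{s,t}\|\leq C_n\,\omega(s,t)^{n/p},\qquad s\leq t,\quad n\geq1,
\]
for some control $\omega$ and constants $C_n$. Its \emph{signature} is $S:=X_1$, and its \emph{logarithmic signature} is $\rho:=\log S$.
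\end{defi}

By Lyons' extension theorem (\cite[Thm.~2.2.1]{Lyo}, see also \cite[Ch.~9]{FV}), these are exactly the lifts of weakly geometric $p$-rough paths, and one can take $C_n=C^n/\Gamma(1+n/p)$. For $p<2$ they are the iterated integrals of continuous paths of finite $p$-variation in $V$. Our statements do not depend on the parametrization. Using a multiple of $t+\omega(0,t)$ as time, we therefore assume that
\begin{equation}
\label{eq:decay}
 \|X^{(n)}_{s,t}\|\leq\frac{C^n\,|t-s|^{n/p}}{\Gamma(1+n/p)}.
\end{equation}
In particular $X_t\in\G$. From now on $X$, $S$ and $\rho$ are fixed, and $m:=\lfloor p\rfloor$.

We write $X*Y$ for concatenation and $\overleftarrow X$ for time reversal. A rough path is \emph{reduced} if $t\mapsto X_t$ is injective. The following result is needed only for Corollary~\ref{cor:reduced}.

\begin{theo}[{\cite[Sec.~4]{BGLY}}]
\label{thm:BGLY}
Two reduced $p$-rough paths with the same signature differ by a reparametrization.
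\end{theo}

\subsection{Matrix developments}

A \emph{representation} of size $N$ is a continuous real-linear map $A:V\to M_N(\C)$. It can be written as $A=\sum_{j=1}^de_jA_j$, with $e_j\in V^*$ and $A_j\in M_N(\C)$. We call it \emph{skew-Hermitian} if its values lie in $\mathfrak u(N)$, and we then take $A_j\in\mathfrak u(N)$. For a word $w=j_1\cdots j_n$, put $e_w=e_{j_1}\cdots e_{j_n}$ and $A_w=A_{j_1}\cdots A_{j_n}$. The \emph{development} of $u\in T((V))$ is the series
\[
 u(A):=\sum_{n\geq0}u^{(n)}(A),\qquad u^{(n)}(A):=\sum_{|w|=n}\langle u,e_w\rangle A_w .
\]
Since $\|u^{(n)}(A)\|\leq\|u^{(n)}\|\big(\sum_j\|e_j\|\|A_j\|\big)^n$, the map $u\mapsto u(A)$ is an algebra morphism on entire elements. We set $A\odot A':=A\otimes1+1\otimes A'$, and we denote the entrywise conjugate of $A$ by $\bar A$. The next lemma is standard; see \cite{CL}.

\begin{lemma}
\label{lem:dev}
\leavevmode
\begin{enumerate}[label=\roman*)]
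\item For $u\in\G$ we have $u(A\odot A')=u(A)\otimes u(A')$ and $u(\bar A)=\overline{u(A)}$. If $A$ is skew-Hermitian, then $u(A)$ is unitary.
\item If $a\in V^{\otimes n}$ satisfies $a(A)=0$ for every skew-Hermitian $A$, then $a=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first identity is the multiplicativity of $u$ for the shuffle product, and the second holds because $u$ is real. For skew-Hermitian $A$, the formula for $u^{-1}$ gives $u(A)^*=u^{-1}(A)$.

For ii), fix $e_1,\ldots,e_n$. The polynomial $(A_j)\mapsto a(\sum_je_jA_j)$ vanishes on $\mathfrak u(n+1)^n$, hence on its complexification $M_{n+1}(\C)^n$. Taking for $A_j$ the matrix unit $E_{j,j+1}$ gives $\langle a,e_1\cdots e_n\rangle=0$.
\end{proof}

We call $\rho(A)$ the \emph{Magnus series} of $A$. We have $\sum_{n\geq1}r^n\|S^{(n)}\|<1$ for small $r>0$. Hence $\rho$ has positive radius of convergence, and for every representation $A$,
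\begin{equation}
\label{eq:small}
 \exp\big(\rho(sA)\big)=S(sA)\qquad\text{for small }|s|.
\end{equation}

\section{Conditional logarithms and resonances}
\label{sec:cond}

In \eqref{eq:CEF}, the logarithm of the second component is treated as given. To imitate this, we first construct a logarithm of every unitary development of $S$, whether or not the Magnus series converges. We then adjoin the transported component.

\subsection{Weights}

Let $A$ be skew-Hermitian. The function $s\mapsto S(sA)$ is entire, and it is unitary for real $s$. Rellich's theorem for normal matrices \cite[Ch.~II, Thm.~1.10]{Kato} states that its eigenvalues and eigenprojections are analytic along the real axis. Since $S(0)=1$, we can write
\begin{equation}
\label{eq:rellich}
 S(sA)=\sum_j\ee^{2\pi\ii\lambda_j(s)}\,\Pi_j(s),\qquad s\in\R.
\end{equation}
Here the $\Pi_j$ are analytic families of non-zero, mutually orthogonal projections with sum $1$, and the $\lambda_j:\R\to\R$ are pairwise different analytic functions with $\lambda_j(0)=0$.

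\begin{defi}
The \emph{radial logarithm} of $S$ at $A$ is $L(A):=2\pi\ii\sum_j\lambda_j(1)\Pi_j(1)$. A \emph{weight vector} of \emph{weight} $\lambda\in\R$ is a pair $(A,\xi)$, where $A$ is skew-Hermitian and $\xi$ is a non-zero row vector with
\[
 \xi L(A)=2\pi\ii\lambda\,\xi .
\]
\end{defi}

\begin{lemma}
\label{lem:weights}
\leavevmode
\begin{enumerate}[label=\roman*)]
\item The map $s\mapsto L(sA)$ is the unique analytic map $\R\to M_N(\C)$ that vanishes at $0$ and has exponential $S(sA)$. It equals $\rho(sA)$ for small $|s|$. If $\rho(sA)$ converges for all real $s$, the two agree on $\R$.
\item If $(A,\xi)$ and $(A',\xi')$ have weights $\lambda$ and $\lambda'$, then $(A\odot A',\xi\otimes\xi')$ has weight $\lambda+\lambda'$, and $(\bar A,\bar\xi)$ has weight $-\lambda$. Moreover, $L(A\oplus A')=L(A)\oplus L(A')$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $s\mapsto2\pi\ii\sum_j\lambda_j(s)\Pi_j(s)$ is analytic, vanishes at $0$ and has exponential $S(sA)$. Any map with these properties is the principal logarithm of $S(sA)$ near $0$, so it is unique by analytic continuation. Uniqueness, applied to the multiples of $A$, identifies this map with $s\mapsto L(sA)$. The assertions on $\rho$ follow from \eqref{eq:small} and analytic continuation.

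By uniqueness and Lemma~\ref{lem:dev}, we have $L(A\odot A')=L(A)\otimes1+1\otimes L(A')$ and $L(\bar A)=\overline{L(A)}$, as well as the formula for direct sums. This proves ii).
\end{proof}

\begin{lemma}
\label{lem:branch}
Assume $S\neq\uno$. There are a skew-Hermitian $A$ and, for $s$ near $1$, analytic families of unit vectors $\xi(s)$ and real numbers $\lambda(s)$ such that $(sA,\xi(s))$ has weight $\lambda(s)$ and $\lambda'(1)\neq0$. Every real number is a weight.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:dev} ii), there is an $A$ for which $s\mapsto S(sA)$ is not constant. Some $\lambda=\lambda_j$ in \eqref{eq:rellich} is then non-constant, and after rescaling $A$ we have $\lambda'(1)\neq0$. Choose $\xi_0\neq0$ with $\xi_0\Pi_j(1)=\xi_0$, and let $\xi(s)$ be the normalization of $\xi_0\Pi_j(s)$. The weights form a subgroup of $\R$ by Lemma~\ref{lem:weights}. This subgroup contains an interval, so it is $\R$.
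\end{proof}

\subsection{Affine developments}

Given a representation $A$, a column vector $\eta\in\C^N$ and $e\in V^*$, consider the representation
\[
 \widetilde A(v):=\begin{pmatrix}A(v)&e(v)\eta\\0&0\end{pmatrix}.
\]
For $u\in\G$, multiplication of block matrices gives
\begin{equation}
\label{eq:beta}
 u(\widetilde A)=\begin{pmatrix}u(A)&\beta(u)\\0&1\end{pmatrix},
 \qquad
 \beta(u)=\beta_{A,\eta,e}(u):=\sum_w\langle u,e_we\rangle A_w\eta .
\end{equation}
Consequently
\begin{equation}
\label{eq:cocycle}
 \beta(uu')=\beta(u)+u(A)\beta(u').
\end{equation}
Up to the order of the factors, the pairs $(\beta(u),u(A))$ thus multiply by the rule of conditionally monotone convolution.

\begin{defi}
Suppose that the Magnus series of $\widetilde A$ converges. Its upper right block $\mathsf P\in\C^N$ is called the \emph{conditional logarithm} of $S$ associated with $(A,\eta,e)$.
\end{defi}

For a matrix $M$, we write $W_M:=\sum_{n\geq0}M^n/(n+1)!$.

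\begin{prop}
\label{prop:W}
Suppose that the Magnus series of every representation converges. Then, for skew-Hermitian $A$,
\begin{equation}
\label{eq:W}
 \beta(S)=W_{L(A)}\,\mathsf P .
\end{equation}
In particular, $\xi\beta(S)=0$ whenever the weight of $(A,\xi)$ is a non-zero integer.
\end{prop}

\begin{proof}
The function $s\mapsto\rho(s\widetilde A)$ is entire, so \eqref{eq:small} extends to $s=1$. Since $\rho(A)=L(A)$ by Lemma~\ref{lem:weights}, we obtain
\[
 S(\widetilde A)=\exp\begin{pmatrix}L(A)&\mathsf P\\0&0\end{pmatrix}
 =\begin{pmatrix}\exp L(A)&W_{L(A)}\mathsf P\\0&1\end{pmatrix}.
\]
This is \eqref{eq:W}. If $(A,\xi)$ has weight $k\in\Z\setminus\{0\}$, then $\xi W_{L(A)}=\frac{\ee^{2\pi\ii k}-1}{2\pi\ii k}\,\xi=0$.
\end{proof}

The last conclusion makes sense without any convergence assumption. We give it a name, which is explained in Remark~\ref{rem:borg}.

\begin{defi}
The signature $S$ is \emph{gapless} if $\xi\beta_{A,\eta,e}(S)=0$ for every weight vector $(A,\xi)$ of non-zero integer weight and all $\eta$ and $e$.
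\end{defi}

\begin{ex}
Let $X$ be the lift of a path $x$ of bounded variation with $x_0=0$, and let $e_0\in V^*$ satisfy $e_0(x_1)=1$. The representation $A=2\pi\ii k\,e_0$ of size one has weight $k$. If $S$ is gapless, then
\[
 \int_0^1\ee^{2\pi\ii k\,e_0(x_t)}\,d\,e(x_t)=0,\qquad k\in\Z\setminus\{0\}.
\]
These are the first-order identities of \cite{BGW}. For $S=\exp(v_1)\exp(v_2)$, with $(e_0,e)$ dual to $(v_1,v_2)$, the integral equals $1$. We recover the fact that the Baker--Campbell--Hausdorff series is not entire. For a closed path, all representations of size one have weight $0$ and give no information.
\end{ex}

Weight zero behaves differently, as the next lemma shows.

\begin{lemma}
\label{lem:nonzero}
If $S\neq\uno$, there are a weight vector $(A^0,\xi^0)$ of weight $0$, a vector $\eta^0$ and $e\in V^*$ such that $\xi^0\beta_{A^0,\eta^0,e}(S)\neq0$.
\end{lemma}

\begin{proof}
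Take $A=\sum_je_jA_j$, $\xi(s)$ and $\lambda(s)$ from Lemma~\ref{lem:branch}. Put $\xi=\xi(1)$ and $\dot S=\frac{d}{ds}S(sA)\big|_{s=1}$. We differentiate the identity $\xi(s)S(sA)\xi(s)^*=\ee^{2\pi\ii\lambda(s)}$. The terms containing the derivative of $\xi(s)$ cancel, because $\xi(s)$ is a unit eigenvector of a unitary matrix. Since $S(A)^{-1}\xi^*=\ee^{-2\pi\ii\lambda(1)}\xi^*$, we get
\begin{equation}
\label{eq:FH}
 \xi\,\dot S\,S(A)^{-1}\xi^*=2\pi\ii\,\lambda'(1)\neq0 .
\end{equation}

The convolution of the grading operator with the antipode is the Dynkin operator, which sends $v_1\cdots v_n$ to $[v_1,[v_2,\ldots,v_n]]$ \cite[Ch.~1]{Reu}. Applied to the character $S$, this identity reads
\[
 \dot S\,S(A)^{-1}=\sum_j\sum_w\langle S,e_we_j\rangle\,(\ad A)_w(A_j)=\sum_j\beta_{\ad A,\,A_j,\,e_j}(S).
\]
Under the identification $M_N(\C)=\C^N\otimes\C^N$, the representation $\ad A$ is $A^0:=A\odot\bar A$, and the functional $M\mapsto\xi M\xi^*$ is $\xi^0:=\xi\otimes\bar\xi$. This pair has weight $0$. By \eqref{eq:FH}, one of the numbers $\xi^0\beta_{A^0,A_j,e_j}(S)$ is non-zero.
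\end{proof}

\section{Resonances as an invariant distribution}
\label{sec:dist}

We now interpret $\xi\beta(S)$ as an integral along $X$ and extend it to smooth integrands. This allows us to speak of its support.

\begin{defi}
A \emph{cylinder function} on $\G$ is a function $f=\phi\circ Z$. Here $Z(u)=\xi u(A)$, for a skew-Hermitian $A$ of size $N$ and a row vector $\xi$, and $\phi:\C^N\to\C$ is smooth in the real sense. A \emph{coefficient} is a cylinder function of the form $f(u)=\xi u(A)\eta$. We say that it has weight $\lambda$ if $(A,\xi)$ does.
\end{defi}

By Lemmas~\ref{lem:dev} and~\ref{lem:weights}, products and complex conjugates of coefficients are coefficients. Weights add under products and change sign under conjugation.

For a cylinder function $f$, define the multilinear forms
\[
 D^nf(u)(v_1,\ldots,v_n):=\partial_{\varepsilon_1}\cdots\partial_{\varepsilon_n}
 f\big(u\exp(\varepsilon_1v_1)\cdots\exp(\varepsilon_nv_n)\big)\Big|_{\varepsilon=0}.
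\]
Put $D_j\phi(z):=\frac{d}{d\varepsilon}\phi(z\exp(\varepsilon A_j))|_{\varepsilon=0}$, and $D_w:=D_{j_1}\cdots D_{j_n}$ for $w=j_1\cdots j_n$. Then $D^nf(u)=\sum_{|w|=n}D_w\phi(Z(u))\,e_w$. Given $e\in V^*$, and writing $Z_t:=Z(X_t)$, we set
\begin{equation}
\label{eq:germ}
 \Xi_{s,t}:=\sum_{n<m}\big\langle X_{s,t},\,D^nf(X_s)\,e\big\rangle
 =\sum_{|w|<m}D_w\phi(Z_s)\,\langle X_{s,t},e_we\rangle .
\end{equation}
The first expression shows that $\Xi$ depends only on $f$ and $e$, and not on the presentation $f=\phi\circ Z$. The next lemma is a case of rough integration \cite{Lyo,Gub}. We include a proof of the form that we need.

\begin{lemma}
\label{lem:integral}
The sums $\sum_{[s,t]}\Xi_{s,t}$ over partitions of $[0,1]$ converge to a number $I(f,e)$ as the mesh tends to $0$. Moreover:
\begin{enumerate}[label=\roman*)]
\item For fixed $A$, $\xi$ and $e$, the map $\phi\mapsto I(\phi\circ Z,e)$ is a distribution on $\C^N$ whose support is contained in $\{Z_t:t\in[0,1]\}$. It is bounded by $C\|\phi\|_{C^m(\mathbb B)}$, where $\mathbb B$ is the closed ball of radius $|\xi|+1$ about $0$.
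\item If $f(u)=\xi u(A)\eta$, then $I(f,e)=\xi\beta_{A,\eta,e}(S)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The constants below do not depend on $\phi$ or on the times. We first claim that, for $0\leq k<m$,
\begin{equation}
\label{eq:taylor}
 \Big|\phi(Z_t)-\sum_{|w|\leq k}D_w\phi(Z_s)\langle X_{s,t},e_w\rangle\Big|
 \leq C\|\phi\|_{C^{k+1}(\mathbb B)}\,|t-s|^{(k+1)/p}.
\end{equation}
If $\phi$ is a fixed monomial in the coordinates and their conjugates, then $f=\phi\circ Z$ is a coefficient. In that case $f(X_t)=\sum_{n\geq0}\langle X_{s,t},D^nf(X_s)\rangle$, and \eqref{eq:decay} shows that the left-hand side is $O(|t-s|^{(k+1)/p})$.

For general $\phi$, note that $|Z_t|=|\xi|$ and $|Z_t-Z_s|\leq C|t-s|^{1/p}$. Replace $\phi$ by its Taylor polynomial of degree $k$ at $Z_s$. This leaves $D_w\phi(Z_s)$ unchanged for $|w|\leq k$, and it changes $\phi(Z_t)$ by at most the right-hand side of \eqref{eq:taylor}. The Taylor polynomial is a combination of the monomials of degree at most $k$, with scalars bounded by $C\|\phi\|_{C^k(\mathbb B)}$. The claim follows.

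For $s\leq r\leq t$, the identity $X_{s,t}=X_{s,r}X_{r,t}$ gives
\[
 \Xi_{s,t}-\Xi_{s,r}-\Xi_{r,t}
 =\sum_{|w|<m}\Big(\sum_{|w'|<m-|w|}D_{w'}D_w\phi(Z_s)\langle X_{s,r},e_{w'}\rangle-D_w\phi(Z_r)\Big)\langle X_{r,t},e_we\rangle .
\]
Apply \eqref{eq:taylor} to $D_w\phi$ with $k=m-1-|w|$. It bounds this expression by $\kappa|t-s|^{(m+1)/p}$, where $\kappa=C\|\phi\|_{C^m(\mathbb B)}$. As $(m+1)/p>1$, the sewing lemma \cite[Lem.~4.2]{FH} shows that the sums converge and that $|I(f,e)-\Xi_{0,1}|\leq C\kappa$. If $\phi$ vanishes near $\{Z_t:t\in[0,1]\}$, then $\Xi=0$. This proves i).

In the situation of ii), we have $D_w\phi(Z_s)=\xi X_s(A)A_w\eta$. By \eqref{eq:cocycle}, \eqref{eq:beta} and \eqref{eq:decay},
\[
 \xi\beta(X_t)-\xi\beta(X_s)=\xi X_s(A)\beta(X_{s,t})=\Xi_{s,t}+O\big(|t-s|^{(m+1)/p}\big).
\]
Summing over a partition and letting the mesh tend to $0$ proves ii).
\end{proof}

The following proposition is the central step of the paper.

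\begin{prop}
\label{prop:orbit}
Suppose that $S\neq\uno$ is gapless. There is a time $t_0\in[0,1]$ with the following property. For every $\vartheta\in\R$ there is $\sigma\in[0,1]$ such that
\begin{equation}
\label{eq:orbit}
 \xi X_\sigma(A)=\ee^{2\pi\ii k\vartheta}\,\xi X_{t_0}(A)
\end{equation}
holds simultaneously for all $k\in\Z$ and all weight vectors $(A,\xi)$ of weight $k$.
\end{prop}

\begin{proof}
Fix $(A^0,\xi^0)$, $\eta^0$ and $e$ as in Lemma~\ref{lem:nonzero}. Let $F=\{(A^j,\xi^j):0\leq j\leq l\}$ be a finite set of weight vectors that contains $(A^0,\xi^0)$ and whose weights $k_j$ are integers. Put
\[
 Z^F(u):=\big(\xi^0u(A^0),\ldots,\xi^lu(A^l)\big),\qquad K_F:=\{Z^F(X_t):t\in[0,1]\}.
\]
The map $Z^F$ has the form required in Lemma~\ref{lem:integral}, for the direct sum of the $A^j$. The circle $\R/\Z$ acts unitarily on its target space by
\[
 R_\vartheta(z_0,\ldots,z_l):=\big(\ee^{2\pi\ii k_0\vartheta}z_0,\ldots,\ee^{2\pi\ii k_l\vartheta}z_l\big).
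\]
Consider the distribution $T(\phi):=I(\phi\circ Z^F,e)$. It is supported in the compact set $K_F$. It is non-zero, because it does not vanish on $\phi(z)=z_0\eta^0$, by Lemmas~\ref{lem:nonzero} and~\ref{lem:integral}~ii).

We claim that $T$ is invariant under the circle. A monomial $\phi$ in the coordinates and their conjugates satisfies $\phi\circ R_\vartheta=\ee^{2\pi\ii k\vartheta}\phi$ for some $k\in\Z$, and $\phi\circ Z^F$ is a coefficient of the same weight $k$. If $k\neq0$, then $T(\phi)=0$ by Lemma~\ref{lem:integral}~ii), since $S$ is gapless. Thus $T(\phi\circ R_\vartheta)=T(\phi)$ for all polynomials. Polynomials approximate smooth functions in the $C^m$ norm on a ball, so the claim follows from Lemma~\ref{lem:integral}~i).

The support of $T$ is therefore a non-empty invariant subset of $K_F$. Hence the closed set
\[
 J_F:=\big\{t\in[0,1]:\ R_\vartheta Z^F(X_t)\in K_F\ \text{ for all }\vartheta\big\}
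\]
is non-empty. These sets decrease as $F$ grows, so by compactness they have a common point $t_0$. Now fix $\vartheta$. The sets
\[
 \big\{\sigma\in[0,1]:\ Z^F(X_\sigma)=R_\vartheta Z^F(X_{t_0})\big\}
\]
are again closed, non-empty and decreasing in $F$. Any point of their intersection satisfies \eqref{eq:orbit}.
\end{proof}

\section{A characterization of entire logarithmic signatures}
\label{sec:main}

It remains to lift the orbit found in Proposition~\ref{prop:orbit} to the group of characters, and to compare its regularity with that of $X$. The next lemma performs the lift.

\begin{lemma}
\label{lem:lift}
Assume $S\neq\uno$. Let $u\in\G$ and $\vartheta\in\R$ be such that $\xi u(A)=\ee^{2\pi\ii k\vartheta}\xi$ for all $k\in\Z$ and all weight vectors $(A,\xi)$ of weight $k$. Then $u=\exp(\tau\rho)$ for some $\tau\in\vartheta+\Z$.
\end{lemma}

\begin{proof}
Let $(A,\xi)$ and $(A',\xi')$ have the same weight $\lambda\in\R$, not necessarily an integer. Then $(A\odot\overline{A'},\xi\otimes\overline{\xi'})$ has weight $0$, so
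\[
 \xi u(A)\otimes\overline{\xi'u(A')}=\xi\otimes\overline{\xi'}.
\]
Taking the two weight vectors equal shows that $\xi u(A)=c\,\xi$ with $|c|=1$. The general case then shows that $c$ depends only on $\lambda$. We write $c=\chi(\lambda)$.

By Lemma~\ref{lem:branch}, the function $\chi$ is defined on all of $\R$. Taking tensor products shows that $\chi(\lambda+\lambda')=\chi(\lambda)\chi(\lambda')$. Along the family of Lemma~\ref{lem:branch}, the function
\[
 \chi(\lambda(s))=\xi(s)\,u(sA)\,\xi(s)^*
\]
is continuous in $s$, and $s\mapsto\lambda(s)$ is a local diffeomorphism at $1$. Hence $\chi$ is continuous at one point, and so everywhere. It follows that $\chi(\lambda)=\ee^{2\pi\ii\tau\lambda}$ for some $\tau\in\R$. The hypothesis for $k=1$ gives $\tau\in\vartheta+\Z$.

Since $L(A)$ is diagonalizable, we have proved that $u(A)=\exp(\tau L(A))$ for every skew-Hermitian $A$. By Lemma~\ref{lem:weights}~i), this gives $u(sA)=\exp(\tau\rho(sA))$ for small $|s|$. We compare powers of $s$ and conclude by Lemma~\ref{lem:dev}~ii).
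\end{proof}

\begin{theo}
\label{thm:main}
Let $p\geq1$, and let $X$ be a $p$-rough path with signature $S$ and logarithmic signature $\rho$. The following are equivalent.
\begin{enumerate}[label=\roman*)]
\item $\rho$ has infinite radius of convergence.
\item The Magnus series $\rho(A)$ converges for every representation $A$.
\item $S$ is gapless.
\item There are $t_0\in[0,1]$ and a Lie polynomial $Q$ of degree at most $\lfloor p\rfloor$ such that
\[
 S=X_{t_0}\exp(Q)\,X_{t_0}^{-1}.
\]
\end{enumerate}
\end{theo}

\begin{proof}
Clearly i) implies ii), and ii) implies iii) by Proposition~\ref{prop:W}. If iv) holds, then $\rho=X_{t_0}QX_{t_0}^{-1}$ is a product of entire elements, which gives i).

Assume iii). If $S=\uno$, take $Q=0$. Otherwise let $t_0$ be given by Proposition~\ref{prop:orbit}, and put
\[
 U:=X_{t_0},\qquad Q:=U^{-1}\rho\,U\in\mathfrak g .
\]
Then $S=U\exp(Q)U^{-1}$, and we must show that $Q^{(n)}=0$ for $n>p$.

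For $\vartheta\in\R$, choose $\sigma=\sigma(\vartheta)$ as in \eqref{eq:orbit}. Lemma~\ref{lem:lift} applies to $u=X_\sigma U^{-1}$ and yields $\tau(\vartheta)\in\vartheta+\Z$ with
\begin{equation}
\label{eq:line}
 X_{\sigma(\vartheta)}=\exp\big(\tau(\vartheta)\rho\big)\,U=U\exp\big(\tau(\vartheta)Q\big).
\end{equation}
Let $q\geq2$ be an integer, and let $\vartheta$ run through $0,\frac1q,\ldots,\frac{q-1}q$. Two different values $\vartheta,\vartheta'$ among these satisfy $0\leq\sigma(\vartheta')-\sigma(\vartheta)\leq\frac1{q-1}$. On the other hand $|\tau(\vartheta')-\tau(\vartheta)|\geq\frac1q$, because $\vartheta'-\vartheta$ is at distance at least $\frac1q$ from $\Z$. By \eqref{eq:line},
\[
 \log X_{\sigma(\vartheta),\sigma(\vartheta')}=\big(\tau(\vartheta')-\tau(\vartheta)\big)\,Q .
\]
The component of degree $n$ of $\log X_{s,t}$ is a finite linear combination of products of components of $X_{s,t}$ of total degree $n$. By \eqref{eq:decay}, its norm is at most $C'_n|t-s|^{n/p}$. Therefore
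\[
 \|Q^{(n)}\|\leq C'_n\,\frac{q}{(q-1)^{n/p}} .
\]
For $n>p$, the right-hand side tends to $0$ as $q\to\infty$.
\end{proof}

\begin{rem}
Every case allowed by the theorem occurs. Let $\alpha$ be any $p$-rough path, let $Q$ be a Lie polynomial of degree at most $p$, and let $\pi_Q$ be the pure rough path $t\mapsto\exp(tQ)$, $t\in[0,1]$. Then $\alpha*\pi_Q*\overleftarrow\alpha$ is a $p$-rough path satisfying iv).
\end{rem}

Conjugation does not change the lowest non-zero component of a series. We thus obtain a criterion that involves only the first levels of a non-trivial signature.

\begin{cor}
If $S\neq\uno$ and $S^{(1)}=\cdots=S^{(\lfloor p\rfloor)}=0$, then $\rho$ has finite radius of convergence. In particular, this holds for every closed path of finite $p$-variation, $p<2$, with non-trivial signature.
\end{cor}

For reduced paths, the theorem describes the path itself.

\begin{cor}
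\label{cor:reduced}
A reduced $p$-rough path $X$ has an entire logarithmic signature if and only if it is a reparametrization of $\alpha*\pi_Q*\overleftarrow\alpha$, where $\alpha$ is a possibly constant $p$-rough path and $Q\neq0$ is a Lie polynomial of degree at most $p$. If $X*X$ is also reduced, then $\alpha$ is constant.
\end{cor}

\begin{proof}
Sufficiency was noted above. Conversely, suppose that $\rho$ is entire. Since $X$ is reduced, $S\neq\uno$. Take $t_0$ and $Q\neq0$ from Theorem~\ref{thm:main}, and put
\[
 \Lambda:=\{X_{t_0}\exp(\tau Q):\tau\in\R\}=\{\exp(\tau\rho)X_{t_0}:\tau\in\R\}.
\]
This set is closed for componentwise convergence, because $\tau$ can be read off from a non-zero component of $\tau Q$. It also satisfies $S\Lambda=\Lambda$. Let $a$ be the first time at which $X_a\in\Lambda$. Then $S=X_a\exp(Q)X_a^{-1}$.

Let $\alpha$ be the restriction of $X$ to $[0,a]$, and let $Y:=\alpha*\pi_Q*\overleftarrow\alpha$. The path $Y$ has signature $S$. It runs through three arcs: first $X([0,a])$, then the part of $\Lambda$ from $X_a$ to $SX_a$, and finally $S\,X([0,a])$ backwards. The first arc meets $\Lambda$ only at $X_a$, and the third only at $SX_a\neq X_a$.

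Suppose that the third arc meets the first. Stopping at the first such meeting, we find a simple closed curve within $Y$. After a left translation, its two halves give two reduced $p$-rough paths with the same signature and different images. This contradicts Theorem~\ref{thm:BGLY}. Hence $Y$ is reduced, and by the same theorem $X$ is a reparametrization of $Y$.

Finally, if $\alpha$ is not constant, then $X*X$ contains $\overleftarrow\alpha*\alpha$ and is not reduced.
\end{proof}

\begin{ex}
For $p<2$, the path $\pi_Q$ is a line segment, and the case $p=1$ of Corollary~\ref{cor:reduced} is the Lyons--Sidorova conjecture up to conjugation. When $X*X$ is reduced, the conjecture holds in its original wording. For $2\leq p<3$, the range of Brownian motion, $\pi_Q$ moves with constant velocity and accumulates area at a constant rate.
\end{ex}

\section{Relation with Floquet logarithms}
\label{sec:floquet}

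If $X$ is repeated periodically and $A$ is skew-Hermitian, then $S(A)$ is the monodromy of a periodically driven Schr\"odinger equation. A logarithm of $S(A)$ is a time-independent generator with the same evolution over one period. We now show that such generators can be chosen continuously in $A$, starting from $0$, only for the paths of Theorem~\ref{thm:main}.

\begin{lemma}
\label{lem:cont}
Suppose that $\varepsilon\mapsto L(B+\varepsilon B')$ is continuous at $0$ for all skew-Hermitian representations $B,B'$ of equal size. Then $S$ is gapless.
\end{lemma}

\begin{proof}
Let $(A,\xi)$ have weight $k\in\Z\setminus\{0\}$, and fix $\eta$ and $e$. For real $\varepsilon$, consider the skew-Hermitian representation
\[
 B_\varepsilon(v):=\begin{pmatrix}A(v)&\varepsilon\,e(v)\eta\\-\varepsilon\,e(v)\eta^*&0\end{pmatrix}.
\]
We have $S(B_\varepsilon)=S(B_0)+\varepsilon M+O(\varepsilon^2)$. By \eqref{eq:beta}, the upper right block of $M$ is $\beta(S)$.

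Let $\Pi_\varepsilon$ be the Riesz projection of $S(B_\varepsilon)$ for a small circle about $1$ that encloses no other eigenvalue of $S(B_0)$. It is analytic for $\varepsilon$ near $0$. Since $S(B_0)$ is unitary, $(S(B_0)-1)\Pi_0=\Pi_0(S(B_0)-1)=0$. Therefore
\[
 \varepsilon^{-1}\,\Pi_\varepsilon\big(S(B_\varepsilon)-1\big)\Pi_\varepsilon\longrightarrow\Pi_0M\Pi_0
 \qquad\text{as }\varepsilon\to0 .
\]
The left-hand side is a function of $S(B_\varepsilon)=\exp L(B_\varepsilon)$, so it commutes with $L(B_\varepsilon)$. By continuity, $\Pi_0M\Pi_0$ commutes with $L(B_0)=L(A)\oplus0$.

Multiply this commutation relation on the left by the row $(\xi,0)$ and on the right by the last basis vector. Both are fixed by $\Pi_0$, and we obtain $2\pi\ii k\,\xi\beta(S)=0$.
\end{proof}

\begin{theo}
\label{thm:floquet}
The conditions of Theorem~\ref{thm:main} are also equivalent to each of the following.
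\begin{enumerate}[label=\roman*),start=5]
\item The Magnus series converges for every skew-Hermitian representation.
\item For all $N,d\geq1$ and $e_1,\ldots,e_d\in V^*$, there is a continuous map $H:\mathfrak u(N)^d\to M_N(\C)$ such that $H(0)=0$ and
\[
 \exp H(A_1,\ldots,A_d)=S\Big(\sum_je_jA_j\Big).
\]
\end{enumerate}
\end{theo}

\begin{proof}
If $\rho$ is entire, then v) holds, and vi) holds with $H$ the Magnus series. It remains to show that each of v) and vi) implies the hypothesis of Lemma~\ref{lem:cont}.

Assume v). Then $L(A)=\rho(A)$ for all skew-Hermitian $A$, by Lemma~\ref{lem:weights}. The function $q_n(\varepsilon):=\rho^{(n)}(B+\varepsilon B')$ is a matrix polynomial of degree at most $n$. Convergence at all multiples of $B+\varepsilon B'$ gives $\|q_n(\varepsilon)\|^{1/n}\to0$ for each real $\varepsilon$. By Egorov's theorem, this convergence is uniform on a set $E\subseteq[-1,1]$ of positive measure. The Remez inequality \cite[Sec.~5.1]{BE} gives
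\[
 \sup_{[-1,1]}|q|\leq(8/|E|)^n\sup_E|q|
\]
for every real polynomial $q$ of degree at most $n$. We apply it to the real and imaginary parts of the entries of $q_n$. It follows that $\sum_nq_n(\varepsilon)=L(B+\varepsilon B')$ converges uniformly on $[-1,1]$, so it is continuous.

Assume vi), and identify $(A_1,\ldots,A_d)$ with $A=\sum_je_jA_j$. Any two representations can be written with the same functionals $e_j$, so it suffices to prove that $H=L$. For $j\neq j'$, the function $\lambda_j-\lambda_{j'}$ from \eqref{eq:rellich} is analytic, vanishes at $0$ and is not identically zero. It therefore takes integer values only on a discrete set. Outside a discrete set of values of $s$, the $\Pi_j(s)$ are thus the spectral projections of $S(sA)$.

The matrix $H(sA)$ commutes with its exponential $S(sA)$. Hence it commutes with $L(sA)$ for these $s$, and for all $s$ by continuity. Consequently
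\[
 \exp\big(H(sA)-L(sA)\big)=1 .
\]
So $H(sA)-L(sA)$ is diagonalizable with spectrum in $2\pi\ii\Z$. It is continuous in $s$ and vanishes at $s=0$. Its spectrum is therefore always $\{0\}$, and $H(sA)=L(sA)$.
\end{proof}

\begin{rem}
\label{rem:borg}
In the proof of Lemma~\ref{lem:cont}, the number $\xi\beta(S)$ is the first-order coupling between two Floquet multipliers that collide at $1$. Such couplings are what opens spectral gaps for periodic differential operators. The implication from iii) to iv) in Theorem~\ref{thm:main} can thus be compared with Borg's theorem that a Hill operator with no open gaps has constant potential \cite{Borg}. Borg's theorem involves only $2\times2$ systems, whereas our argument uses all tensor powers. We do not know whether, for finite-dimensional $V$, the size $N$ in Theorem~\ref{thm:floquet} can be bounded in terms of $p$ and $\dim V$.
\end{rem}

\end{document}
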